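\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Mc}{M_{\circ}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[The endpoint of the circular maximal theorem]{The endpoint of the circular maximal theorem in rearrangement-invariant spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain's circular maximal operator is bounded on $L^p(\R^2)$ for $p>2$, but it is not of restricted weak type $(2,2)$. We find its sharp rearrangement inequality, and with it the exact integrability condition for almost everywhere convergence of circular means. The largest rearrangement-invariant space on which the operator is finite is, locally, the small Lebesgue space $L^{(2}$. We determine the optimal domain for every Marcinkiewicz range and the optimal ranges for the limiting Lorentz--Zygmund spaces. The main new estimate is a weak type $(2,2)$ inequality, over all radii at once, for functions with spectrum in an annulus.
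\end{abstract}

\maketitle

\section{Introduction}

When an operator is bounded on $L^p$ for $p$ in an open interval, one would like to know which spaces take over at the end of that interval, and whether they can be improved. Rearrangement-invariant (r.i.) spaces are the natural competitors, since they express all reasonable conditions on the size of a function. Edmunds, Mihula, Musil and Pick \cite{EMMP} found the optimal r.i.\ spaces for the Hardy--Littlewood and fractional maximal operators, the Hilbert transform and the Riesz potential. In each case they could start from a sharp rearrangement inequality, such as $(Mf)^*\approx f^{**}$ for the Hardy--Littlewood operator $M$.

The spherical maximal operator in $\R^d$, $d\ge3$, fits the same pattern. Stein \cite{St} proved that it is bounded on $L^p$ for $p>\frac d{d-1}$, and Bourgain \cite{B1} that it is of restricted weak type at $p=\frac d{d-1}$. Radial functions show that nothing more is true, so locally the limiting space is the Lorentz space $L^{d/(d-1),1}$.

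The plane is different. Let
\[
A_tf(x)=\frac1{2\pi}\int_0^{2\pi}f\bigl(x+t(\cos\theta,\sin\theta)\bigr)\dd\theta,
\qquad \Mc f(x)=\sup_{t>0}A_t|f|(x).
\]
Bourgain \cite{B2} proved that $\Mc$ is bounded on $L^p(\R^2)$ for $p>2$. Other proofs appeared in \cite{MSS,Sch}, and \cite{GH} is a recent exposition. Lee \cite{Lee} obtained endpoint $L^p$--$L^q$ estimates away from the point $p=q=2$. At that point, Leckband \cite{Lec} proved the restricted weak type inequality for radial functions, whereas Seeger, Tao and Wright \cite{STW} used a Besicovitch set to disprove it in general. The dyadic estimates of \cite{MSS} show that the $L^p$ norm of $\Mc$ is $O((p-2)^{-1})$, which by extrapolation covers $L^2(\log L)^\beta$ for $\beta>2$. As far as we know, neither the limiting space nor a sharp rearrangement inequality has been identified.

We find both. Put
\begin{equation}\label{E:S}
Sf(t)=\frac1{\sqrt t}\int_0^t\Bigl(\int_0^sf^*(r)^2\dd r\Bigr)^{1/2}\frac{\mathrm ds}{s\sqrt{1+\log(t/s)}},\qquad t>0.
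\end{equation}
Our principal result, Theorem~\ref{T:main}, states that
\[
(\Mc f)^{**}(t)\le C\,Sf(t),
\]
and that the right-hand side is attained, up to an absolute constant, for every $t$ and every prescribed $f^*$. It follows that $A_tf\to f$ almost everywhere as $t\to0$ if $Sf(1)<\infty$. If $Sf(1)=\infty$, then the circular means of some $h$ with $h^*\le f^*$ diverge almost everywhere. On a set of measure one, $Sf(1)$ is equivalent to the norm of Fiorenza's small Lebesgue space $L^{(2}$; see \cite{F,FK}.

Here are some examples. Circular means differentiate $L^2(\log L)^\beta$ if and only if $\beta>1$. They differentiate the class given by $\int_0^1f^*(t)t^{-1/2}(1-\log t)^\alpha\dd t<\infty$ if and only if $\alpha\ge\frac12$. The exact substitute for the restricted weak type inequality is
\begin{equation}\label{E:halo}
\sup_{0<|E|<\infty}\frac{|\{\Mc\chi_E>\lambda\}|}{|E|}\approx\frac1{\lambda^2}\log\frac1\lambda,\qquad 0<\lambda<\tfrac12 .
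\end{equation}

The difficulty in the upper bound is the following. At level $\lambda$, each radius interacts with about $\log\frac1\lambda$ dyadic frequencies, and each frequency with as many dyadic ranges of radii. The standard $L^2$ argument pays for both and gives \eqref{E:halo} with the logarithm squared. Theorem~\ref{T:single} shows that the second loss does not occur: the adjoint operators belonging to different ranges of radii are almost orthogonal on bounded functions. We deduce this from Wolff's bilinear cone theorem \cite{W} by means of the Whitney decomposition of Tao, Vargas and Vega \cite{TVV}. Bilinear cone estimates were applied to $\Mc$ in \cite{Lee}, and our Theorem~\ref{T:refined} is in the spirit of refined Strichartz inequalities such as that of \cite{R}. For the lower bound we modify the Besicovitch construction of \cite{K} so that its generations can have unequal lengths. This interpolates between the radial example and the example of \cite{STW}.

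\section{Preliminaries}

We write $A\lesssim B$ if $A\le CB$ with a constant that depends only on fixed exponents, and $A\approx B$ if also $B\lesssim A$. We put $\ell(t)=1+|\log t|$.

As usual, $f^*$ is the nonincreasing rearrangement of $f$ and $f^{**}(t)=\frac1t\int_0^tf^*$. We use r.i.\ norms and spaces over $\R^2$ in the sense of \cite{BS}. In particular, they have the Fatou property, they contain the characteristic functions of sets of finite measure, and inclusions between them are continuous. If $\Mc\colon X\to Y$ is bounded, then $Y$ is a \emph{range partner} of $X$ and $X$ is a \emph{domain partner} of $Y$. The smallest range partner and the largest domain partner are called \emph{optimal}.

All functions are taken to be Borel. Then $\{\Mc f>\lambda\}$ is the projection of a Borel set, hence Lebesgue measurable. Theorem~\ref{T:main} will show that changing $f$ on a null set changes $\Mc f$ only on a null set.

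Let $N_f(s)=(\int_0^s(f^*)^2)^{1/2}$. For fixed $s$ this is an r.i.\ norm of $f$. The function $N_f$ is nondecreasing, $s^{-1/2}N_f(s)$ is nonincreasing, and
\[
t^{1/2}Sf(t)=\int_0^1N_f(ts)\,\ell(s)^{-1/2}\frac{\mathrm ds}s .
\]
Hence $Sf$ is nonincreasing, $t^{1/2}Sf(t)$ is nondecreasing, and $Sf\gtrsim f^{**}$. A calculation gives
\begin{equation}\label{E:Schi}
S\chi_E(t)\approx1\quad(t\le|E|),\qquad
S\chi_E(t)\approx\bigl(|E|/t\bigr)^{1/2}\ell\bigl(|E|/t\bigr)^{1/2}\quad(t\ge|E|).
\end{equation}
Thus $f\mapsto Sf(t)$ is an r.i.\ norm for each $t$.

We shall also use a discrete form of $S$. For integers $m\ge0$ and $n\ge1$ set
\[
s_m=e^{1-2^m},\quad H_m=[2^m,2^{m+1})\cap\Z,\quad a_n=e^{-n/2}f^*(e^{-n}),\quad B_m=\Bigl(\sum_{n\in H_m}a_n^2\Bigr)^{1/2}.
\]
By monotonicity, $B_m\lesssim N_f(s_m)\lesssim\sum_{k\ge m}B_k$. Splitting the integral in \eqref{E:S} at the points $s_k$, we obtain
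\begin{equation}\label{E:disc}
Sf(1)\approx\sum_{m\ge0}2^{m/2}N_f(s_m)\approx\sum_{m\ge0}2^{m/2}B_m,\qquad
s_m^{1/2}Sf(s_m)\lesssim\sum_{k\ge m}2^{k/2}B_k .
\end{equation}

The \emph{spectrum} of a function is the support of its Fourier transform. Let $\mathbb A=\{\frac12\le|\xi|\le2\}$. Fix a smooth $\beta\ge0$, supported in $[\frac12,2]$, with $\sum_{l\in\Z}\beta(2^{-l}r)=1$ for $r>0$. Put $P_l=\beta(2^{-l}|D|)$, and let $U_t=e^{it|D|}$ be the half-wave propagator. The multiplier of $A_t$ is $J_0(t|\xi|)$, and for $r\ge\frac12$,
\begin{equation}\label{E:bessel}
J_0(r)=\sum_\pm\omega_\pm(r)e^{\pm ir}=\sum_\pm c_\pm r^{-1/2}e^{\pm ir}+\rho(r),
\end{equation}
where $|\omega_\pm^{(k)}(r)|\le C_kr^{-1/2-k}$ and $|\rho(r)|+|\rho'(r)|\lesssim r^{-3/2}$. We shall repeatedly use the elementary inequality
\begin{equation}\label{E:sob}
\sup_I|u|^2\lesssim\int_I\bigl(|u|^2+|u'|^2\bigr),\qquad\text{$I$ an interval with $|I|\ge1$.}
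\end{equation}

Two deeper results are taken from the literature. The first is the decay estimate behind Bourgain's theorem \cite{B2,MSS}: there is $\eta>0$ such that
\begin{equation}\label{E:MSS}
\Bigl\|\sup_{1\le t\le2}|A_tP_kf|\Bigr\|_4\lesssim2^{-\eta k}\|f\|_4,\qquad k\ge1 .
\end{equation}
The second is the bilinear cone theorem \cite{W} (see also \cite{T}). Let $q>\frac53$ and $\delta>0$. If the spectra of $h_1$ and $h_2$ lie in $\{\delta\le|\xi|\le1/\delta\}$ and are at angular distance at least $\delta$, then
\begin{equation}\label{E:wolff}
\|U_th_1\cdot U_th_2\|_{L^q(\R^2\times\R)}\le C_{q,\delta}\|h_1\|_2\|h_2\|_2 .
\end{equation}

\section{The half-wave propagator}

Let $f$ have spectrum in $\mathbb A$ and let $T\ge1$. By \eqref{E:sob}, the $L^2$ norm of $\sup_{|t|\le2T}|U_tf|$ is at most $CT^{1/2}\|f\|_2$. We show that this bound improves once the contribution of a single narrow sector is set aside.

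\emph{Dyadic arcs} are the arcs of directions obtained from $[0,2\pi)$ by repeated bisection. Let $\alpha_*=\pi/64$, and let $\alpha_0\le\alpha_*$ be the length of a dyadic arc. Fix a partition of unity $\{\zeta_\tau\}$ on $\R^2\setminus\{0\}$, indexed by the dyadic arcs $\tau$ of length $\alpha_0$, with the following properties. Each $\zeta_\tau$ is smooth, nonnegative and homogeneous of degree zero. It vanishes at angular distance greater than $\alpha_0/4$ from $\tau$, and its $k$-th angular derivative is $O(\alpha_0^{-k})$.

\begin{theorem}\label{T:refined}
Suppose that $K=\alpha_0T^{1/2}\ge1$, and let $f\in L^2$ have spectrum in $\mathbb A$. Then there is a function $R$ such that $\|R\|_2\lesssim K^{-1/14}T^{1/2}\|f\|_2$ and
\[
\sup_{|t|\le2T}|U_tf(x)|\lesssim\sup_{\tau}\sup_{|t|\le2T}\|U_t\zeta_\tau(D)f\|_\infty+R(x),\qquad x\in\R^2 .
\]
\end{theorem}

The proof rests on a bilinear maximal estimate.

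\begin{lemma}\label{L:bil}
Let $T^{-1/2}\le\alpha\le\alpha_*$. Suppose that the spectra of $f_1,f_2\in L^2$ lie in $\mathbb A$, are contained in one sector of aperture $5\alpha$, and are at angular distance at least $\alpha/2$. Then
\[
\int_{\R^2}\sup_{|t|\le2T}|U_tf_1\cdot U_tf_2|\dd x\lesssim T(\alpha^2T)^{-1/14}\|f_1\|_2\|f_2\|_2 .
\]
\end{lemma}

\begin{proof}
We may assume that the sector is centred on the positive $\xi_1$-axis. Put $y=(x_1/T,\,x_2/(\alpha T))$ and $Q_k=\{x:y\in k+[0,1)^2\}$ for $k\in\Z^2$. Take a Schwartz function $\varphi$ with integral one and spectrum in $B(0,\frac1{100})$. By Poisson summation, $\sum_k\varphi(y-k)=1$. Set
\[
f_{i,k}=\varphi(y-k)f_i,\qquad c_{i,k}=\|(1+|y-k|)^{10}f_{i,k}\|_2 ,
\]
so that $\sum_kc_{i,k}^2\lesssim\|f_i\|_2^2$. Since $\alpha^2T\ge1$, the spectrum of $f_{i,k}$ is within $\alpha/100$ of that of $f_i$. Hence all these spectra lie in
\[
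\Gamma=\{\tfrac13\le|\xi|\le3,\ |\arg\xi|\le3\alpha\},
\]
and those with $i=1$ are at angular distance at least $\alpha/4$ from those with $i=2$. We estimate
\[
I(k,k_1,k_2)=\int_{Q_k}\sup_{|t|\le2T}|U_tf_{1,k_1}\cdot U_tf_{2,k_2}|\dd x
\]
in two ways.

Consider the linear map of $\R^3$ that fixes $\xi_3+\xi_1$, divides $\xi_2$ by $\alpha$ and divides $\xi_3-\xi_1$ by $\alpha^2$. It preserves the cone $\xi_3=|\xi|$ and has determinant $\alpha^{-3}$. On the part of the cone above $\Gamma$ it multiplies the measure $\mathrm d\xi$ by a factor comparable to $\alpha^{-1}$. It takes our two spectra to sets to which \eqref{E:wolff} applies with an absolute $\delta$. Changing variables, we get for $q=\frac74$
\[
\|U_tf_{1,k_1}\cdot U_tf_{2,k_2}\|_{L^q(\R^3)}\lesssim\alpha^{1-3/q}c_{1,k_1}c_{2,k_2}.
\]
As a function of $t$, the product has spectrum in $[0,6]$. By Bernstein's inequality, its supremum in $t$ is bounded by a multiple of its $L^q(\mathrm dt)$ norm. H\"older's inequality on $Q_k$ now gives
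\begin{equation}\label{E:I1}
I(k,k_1,k_2)\lesssim(\alpha T^2)^{3/7}\alpha^{-5/7}c_{1,k_1}c_{2,k_2}=T(\alpha^2T)^{-1/7}c_{1,k_1}c_{2,k_2}.
\end{equation}

Next, multiplication by $y_1$ and $y_2$ corresponds on the Fourier side to $iT^{-1}\partial_1$ and $i(\alpha T)^{-1}\partial_2$. On $\Gamma$ we have $\partial_2|\xi|=O(\alpha)$, and $(\alpha T)^2\ge T$. Therefore any nonempty product of these two operators, applied to $t|\xi|$, gives a function bounded on $\Gamma$ uniformly in $|t|\le2T$. By the Leibniz rule and Plancherel's theorem,
\[
\|(1+|y-k_i|)^{10}U_tf_{i,k_i}\|_2+\|(1+|y-k_i|)^{10}\partial_tU_tf_{i,k_i}\|_2\lesssim c_{i,k_i},\qquad|t|\le2T .
\]
Together with \eqref{E:sob} and the Cauchy--Schwarz inequality, this yields
\begin{equation}\label{E:I2}
I(k,k_1,k_2)\lesssim T(1+|k-k_1|)^{-10}(1+|k-k_2|)^{-10}c_{1,k_1}c_{2,k_2}.
\end{equation}
Take the geometric mean of \eqref{E:I1} and \eqref{E:I2} and sum over $k,k_1,k_2$. Since $(1+|k|)^{-5}$ is summable over $\Z^2$, the Cauchy--Schwarz and Young inequalities complete the proof.
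\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:refined}]
For a dyadic arc $\sigma$ of length at least $\alpha_0$ put
\[
\zeta_\sigma=\sum_{\tau\subset\sigma}\zeta_\tau,\qquad w_\sigma=U_t\zeta_\sigma(D)f,\qquad G_\sigma=\Bigl(\sum_{\tau\subset\sigma}|w_\tau|^2\Bigr)^{1/2}.
\]
It suffices to estimate $w_\Sigma$ for each of the $128$ dyadic arcs $\Sigma$ of length $\alpha_*$.

For dyadic subarcs of $\Sigma$ of the same length $\alpha\ge\alpha_0$, write $\sigma\sim\sigma'$ if they are not adjacent but their parents are distinct and adjacent. Each $\sigma$ has at most three partners. Any pair $(\tau,\tau')$ of arcs of length $\alpha_0$ in $\Sigma$ that are neither equal nor adjacent satisfies $\tau\subset\sigma$, $\tau'\subset\sigma'$ for exactly one pair $\sigma\sim\sigma'$. Expanding $w_\Sigma^2$ and $(G_\Sigma^2)^2$ accordingly, we find
\[
|w_\Sigma|^2\le3G_\Sigma^2+\sum_{\sigma\sim\sigma'}|w_\sigma w_{\sigma'}|,\qquad
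G_\Sigma^4\le3G_\Sigma^2\max_\tau|w_\tau|^2+\sum_{\sigma\sim\sigma'}G_\sigma^2G_{\sigma'}^2 .
\]
The second inequality implies $G_\Sigma^2\lesssim\max_\tau|w_\tau|^2+\sum_{\sigma\sim\sigma'}G_\sigma G_{\sigma'}$. The pointwise bound for $w_\Sigma$ therefore holds with
\[
R^2=\sum_{\sigma\sim\sigma'}\sup_{|t|\le2T}\bigl(|w_\sigma w_{\sigma'}|+G_\sigma G_{\sigma'}\bigr).
\]

Let $\sigma\sim\sigma'$ have length $\alpha$. With independent random signs $\varepsilon_\tau$, Khintchine's inequality gives
\[
\sup_{|t|\le2T}G_\sigma G_{\sigma'}\lesssim\mathbb E\sup_{|t|\le2T}\Bigl|\sum_{\tau\subset\sigma}\varepsilon_\tau w_\tau\Bigr|\,\Bigl|\sum_{\tau\subset\sigma'}\varepsilon_\tau w_\tau\Bigr| .
\]
Lemma~\ref{L:bil} applies for every choice of signs. So the pair $(\sigma,\sigma')$ contributes at most
\[
CT(\alpha^2T)^{-1/14}\|\zeta_\sigma(D)f\|_2\|\zeta_{\sigma'}(D)f\|_2
\]
to $\|R\|_2^2$. The sum over the pairs of length $\alpha$ is at most $CT(\alpha^2T)^{-1/14}\|f\|_2^2$. Summing over dyadic $\alpha\ge\alpha_0$, we obtain $\|R\|_2^2\lesssim TK^{-1/7}\|f\|_2^2$.
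\end{proof}

\section{The frequency-localized maximal operator}

The following weak type $(2,2)$ inequality is the key step of the paper. The radii in it are not confined to a dyadic range.

\begin{theorem}\label{T:single}
For every $l\in\Z$, $f\in L^2$ and measurable $F\subset\R^2$,
\[
\int_F\sup_{t\ge2^{-l}}|A_tP_lf|\dd x\lesssim|F|^{1/2}\|f\|_2 .
\]
\end{theorem}

Summation over frequencies turns it into an estimate for the full operator.

\begin{theorem}\label{T:N}
Let $f\ge0$ be continuous with compact support. Then, for every integer $N\ge1$ and every measurable $F\subset\R^2$,
\[
\int_F\Mc f\dd x\lesssim N^{1/2}|F|^{1/2}\|f\|_2+2^{-\eta N}|F|^{3/4}\|f\|_4 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:single}]
By dilation we may take $l=0$, and we may assume $|F|<\infty$. Let $k_t$ be the kernel of $A_tP_0$, which is real and even. Let $t(\cdot)\ge1$ be a measurable function with finitely many values, and let $|g|\le1$. Put
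\[
F_j=\{x\in F:2^j\le t(x)<2^{j+1}\},\qquad u_j=\int_{F_j}g(x)k_{t(x)}(\cdot-x)\dd x,\qquad j\ge0 .
\]
By linearization and duality, it suffices to prove $\|\sum_ju_j\|_2^2\lesssim|F|$. The sets $F_j$ are disjoint, so this will follow from
\begin{equation}\label{E:orth}
|\langle u_j,u_i\rangle|\lesssim2^{-(j-i)/56}\bigl(|F_i|+|F_j|\bigr),\qquad 0\le i\le j .
\end{equation}

By \eqref{E:bessel}, \eqref{E:sob} and Plancherel's theorem, $f\mapsto\sup_{T\le t\le2T}|A_tP_0f|$ is bounded on $L^2$ uniformly in $T\ge1$. Hence $\|u_j\|_2\lesssim|F_j|^{1/2}$, which proves \eqref{E:orth} for $j-i<24$.

Suppose now that $j-i\ge24$, and write $T=2^j$, $T'=2^i$. Choose the dyadic length $\alpha_0$ so that
\[
(T/T')^{1/4}\le K=\alpha_0T^{1/2}<2(T/T')^{1/4}.
\]
Then $\alpha_0\le2T^{-1/4}\le\alpha_*$. Set $v=|D|^{-1/2}P_0u_i$, so that $\|v\|_2\lesssim|F_i|^{1/2}$. We claim that
\begin{equation}\label{E:narrow}
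\|U_t\zeta_\tau(D)v\|_\infty\lesssim K(T')^{1/2}\qquad\text{for all $\tau$ and $|t|\le2T$.}
\end{equation}

To see this, split $\zeta_\tau$ smoothly into $O(K)$ angular cutoffs $\zeta$ of aperture $T^{-1/2}$. Fix one, and choose coordinates in which it is centred on the positive $\xi_1$-axis. By \eqref{E:bessel},
\[
U_t\zeta(D)v(x)=\sum_\pm\int_{F_i}g(y)\,\kappa_\pm(x-y;t(y))\dd y ,
\]
where, for $T'\le t'\le2T'$, the Fourier transform of $\kappa_\pm(\cdot\,;t')$ equals $e^{i(t\pm t')\xi_1}\mu(\xi)$ with
\[
\mu(\xi)=e^{i(t\pm t')(|\xi|-\xi_1)}\,\omega_\pm(t'|\xi|)\,|\xi|^{-1/2}\beta(|\xi|)^2\zeta(\xi).
\]
On the support of $\mu$ we have $\xi_1\approx1$, $|\xi_2|\lesssim T^{-1/2}$ and $|\xi|-\xi_1=\xi_2^2/(|\xi|+\xi_1)$. As $|t\pm t'|\le4T$, it follows that $|\partial_1^a\partial_2^b\mu|\lesssim(T')^{-1/2}T^{b/2}$ for $a,b\le2$. Integration by parts gives
\[
|\kappa_\pm(x;t')|\lesssim(TT')^{-1/2}(1+|x_1+t\pm t'|)^{-2}(1+T^{-1/2}|x_2|)^{-2}.
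\]
The supremum of the right-hand side over $t'\in[T',2T']$ has integral in $x$ at most $C(TT')^{-1/2}T'T^{1/2}=C(T')^{1/2}$. Summing over the $O(K)$ cutoffs proves \eqref{E:narrow}.

The second expansion in \eqref{E:bessel} shows that
\[
\sup_{T\le t\le2T}|A_tP_0u_i|\lesssim T^{-1/2}\sup_{|t|\le2T}|U_tv|+\sup_{T\le t\le2T}|\rho(t|D|)P_0u_i| .
\]
By \eqref{E:sob}, the last term has $L^2$ norm at most $CT^{-1}\|u_i\|_2$. To the other term we apply Theorem~\ref{T:refined} and \eqref{E:narrow}. We obtain
\[
|\langle u_j,u_i\rangle|\le\int_{F_j}\sup_{T\le t\le2T}|A_tP_0u_i|\dd x
\lesssim K(T'/T)^{1/2}|F_j|+\bigl(K^{-1/14}+T^{-1}\bigr)|F_i|^{1/2}|F_j|^{1/2}.
\]
In view of the choice of $K$, this gives \eqref{E:orth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:N}]
It suffices to estimate $\int_FA_{t(x)}f(x)\dd x$, where $t(\cdot)>0$ is measurable and takes finitely many values. Define $j=j(x)\in\Z$ by $2^j\le t(x)<2^{j+1}$, and split
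\[
A_{t(x)}f=\sum_{l+j\le0}A_{t(x)}P_lf+\sum_{1\le l+j\le N}A_{t(x)}P_lf+\sum_{l+j>N}A_{t(x)}P_lf .
\]
Put $f_l=(P_{l-1}+P_l+P_{l+1})f$. Then $P_lf=P_lf_l$, and $\sum_l\|f_l\|_p^p\lesssim\|f\|_p^p$ for $p=2$ and $p=4$.

The first sum is the convolution of $f$ with a kernel bounded by $C4^{-j}(1+2^{-j}|\cdot|)^{-3}$. It is therefore dominated by $Mf$ and contributes at most $C|F|^{1/2}\|f\|_2$.

For the second sum, let $F^l=\{x\in F:1\le l+j(x)\le N\}$. Then $\sum_l|F^l|=N|F|$, and $t(x)\ge2^{-l}$ on $F^l$. By Theorem~\ref{T:single}, this sum contributes at most
\[
C\sum_l|F^l|^{1/2}\|f_l\|_2\lesssim N^{1/2}|F|^{1/2}\|f\|_2 .
\]

In the third sum fix $k=l+j$. By \eqref{E:MSS} and dilation,
\[
\Bigl\|\sup_{j\in\Z}\ \sup_{2^j\le t\le2^{j+1}}|A_tP_{k-j}f|\Bigr\|_4^4\lesssim2^{-4\eta k}\sum_j\|f_{k-j}\|_4^4\lesssim2^{-4\eta k}\|f\|_4^4 .
\]
We sum the fourth roots over $k>N$ and apply H\"older's inequality on $F$.
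\end{proof}

\section{The circular maximal operator}

Throughout this section, $f^*$ is assumed to be finite on $(0,\infty)$, as it is for every member of an r.i.\ space. We begin with the sharp rearrangement inequality.

\begin{theorem}\label{T:main}
There are absolute constants $c,C>0$ such that the following holds for every $f$ on $\R^2$ and every $t>0$. First,
\begin{equation}\label{E:upper}
(\Mc f)^{**}(t)\le C\,Sf(t).
\end{equation}
Conversely, there is a function $h\ge0$ on $\R^2$ with $h^*\le f^*$ and
\begin{equation}\label{E:lower}
(\Mc h)^*(r)\ge c\,(t/r)^{1/2}Sf(t)\qquad\text{for all }r\ge t .
\end{equation}
\end{theorem}

The next result settles the differentiation problem for circles in terms of the size of the function.

\begin{theorem}\label{T:diff}
If $Sf(1)<\infty$, then $A_tf\to f$ almost everywhere as $t\to0$. If $Sf(1)=\infty$, then there is $h\ge0$ with $h^*\le f^*$ such that $\limsup_{t\to0}A_th=\infty$ almost everywhere in $\R^2$.
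\end{theorem}

We turn to optimal spaces. Define $X_0$ and $Y_0=L^{2,\infty}+L^\infty$ by the r.i.\ norms
\[
\|f\|_{X_0}=Sf(1),\qquad\|g\|_{Y_0}=\sup_{0<t\le1}t^{1/2}g^{**}(t).
\]

\begin{theorem}\label{T:largest}
For an r.i.\ space $X$ over $\R^2$, the following are equivalent:
\begin{enumerate}
\item[(a)] $X$ has a range partner with respect to $\Mc$;
\item[(b)] $A_tf\to f$ almost everywhere as $t\to0$, for every $f\in X$;
\item[(c)] $X\hookrightarrow X_0$.
\end{enumerate}
Moreover, $\Mc\colon X_0\to Y_0$, and both spaces are optimal.
\end{theorem}

\begin{theorem}\label{T:domain}
Let $\varphi$ be quasiconcave, and let $Y$ be the Marcinkiewicz space with norm $\sup_{t>0}\varphi(t)g^{**}(t)$. If
\begin{equation}\label{E:phi}
\sup_{t\ge1}\varphi(t)\,t^{-1/2}\ell(t)^{1/2}<\infty,
\end{equation}
then $\varrho(f)=\sup_{t>0}\varphi(t)Sf(t)$ is an r.i.\ norm, and it defines the optimal domain partner of $Y$. If \eqref{E:phi} fails, then $Y$ has no domain partner.
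\end{theorem}

Our examples concern Lorentz--Zygmund spaces with first index $2$. For $1\le q\le\infty$ and $\alpha\in\R$, let $X^{q,\alpha}$ be the r.i.\ space over $\R^2$ with norm
\[
\|f\|_{X^{q,\alpha}}=\bigl\|t^{\frac12-\frac1q}\ell(t)^\alpha f^{**}(t)\bigr\|_{L^q(0,1)}.
\]
On sets of finite measure it is the space $L^{2,q;\alpha}$. In particular, $X^{2,\alpha}$ is locally $L^2(\log L)^{2\alpha}$.

\begin{theorem}\label{T:LZ}
Let $\kappa=\max\{\frac12,1-\frac1q\}$. Then $X^{q,\alpha}$ has a range partner if and only if either $\alpha>\kappa$, or $q=1$ and $\alpha=\frac12$. For $\alpha>\kappa$, the optimal range partner $Y$ is given by
\[
\|g\|_Y=\Bigl\|t^{-\frac1q}\ell(t)^{\alpha-\kappa-\frac1q}\sup_{0<s\le t}s^{1/2}g^{**}(s)\Bigr\|_{L^q(0,1)}.
\]
\end{theorem}

\begin{remark}
Theorem~\ref{T:main} and \eqref{E:Schi} give \eqref{E:halo}. They also show that the norm of $\Mc\colon L^p\to L^{p,\infty}$ is comparable to $(p-2)^{-1/2}$ for $2<p\le3$. For the upper bound, insert $N_f(s)\le s^{1/2-1/p}\|f\|_p$ into \eqref{E:S}. For the lower bound, take $f^*=\chi_{(0,1)}$ and $r=t=e^{1/(p-2)}$ in \eqref{E:lower}.
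\end{remark}

\begin{remark}
By \eqref{E:upper}, the inequality $\|Sf\|_{Y(0,\infty)}\lesssim\|f\|_X$ implies $\Mc\colon X\to Y$ for any r.i.\ spaces $X$ and $Y$. We do not claim the converse for every pair, because the function $h$ in \eqref{E:lower} depends on $t$.
\end{remark}

The proofs of the negative statements use a Besicovitch set whose generations have prescribed lengths.

\begin{lemma}\label{L:bes}
Let $d_1\ge d_2\ge\dots\ge0$ and $d_l\le4^{-l}$. Then there are disjoint open sets $E_l\subset\R^2$ with $|E_l|\le10d_l^2$ and the following property. For every $L\ge2$ there is a measurable set $\Omega_L\subset B(0,4L)$ with $|\Omega_L|>L^2$, each point of which is the centre of a circle of radius at most $4L$ that meets every $E_l$ in length at least $d_l$.
\end{lemma}

\begin{proof}
Put $p_l=\sum_{i\ge l}d_i$ and $I_l=(p_{l+1},p_l)$. Then $p_1\le\frac13$ and $\sum_lp_l\le\frac12$. Since $d_i\le d_l^{1/2}2^{-i}$ for $i\ge l$, we also have
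\begin{equation}\label{E:p}
p_l^2\le2^{1-l}d_l .
\end{equation}
Write $\theta\in[0,1)$ as $\sum_{i\ge1}\varepsilon_i(\theta)2^{-i}$, with right-continuous binary digits, and consider the affine functions
\[
\Lambda_\theta(z)=\sum_{i\ge1}\varepsilon_i(\theta)2^{-i}(z-p_i)=\theta z-b(\theta),\qquad b(\theta)=\sum_{i\ge1}\varepsilon_i(\theta)2^{-i}p_i .
\]
Let $\Lambda_\theta^l$ be the part of the first sum with $i<l$. As $\theta$ varies, at most $2^{l-1}$ different functions $\Lambda^l_\theta$ occur. Hence the sets
\[
E_l=\bigl\{(z,y):z\in I_l,\ |y-\Lambda_\theta^l(z)|<10\cdot2^{-l}d_l\text{ for some }\theta\bigr\}
\]
satisfy $|E_l|\le10d_l^2$. They are open and disjoint. For $z\in I_l$ and $i\ge l$ we have $|z-p_i|\le(i-l+1)d_l$, and so
\begin{equation}\label{E:line}
|\Lambda_\theta(z)-\Lambda_\theta^l(z)|\le4\cdot2^{-l}d_l,\qquad z\in I_l .
\end{equation}

For $y\ge2$, consider the circle with centre $(-\theta(y+b(\theta)),y)$ and radius $r=(y+b(\theta))\sqrt{1+\theta^2}$. Since $0\le b\le\frac13$, we have $2\le r\le2y$. The circle is tangent to the graph of $\Lambda_\theta$ at $z=0$. For $|z|\le\frac13$, the horizontal distance from the centre is at most $r/\sqrt2+r/6$. Thus the lower half of the circle is, over this interval, the graph of a function whose second derivative lies in $[0,5]$. By \eqref{E:p}, this function differs from $\Lambda_\theta$ on $I_l$ by at most $\frac52p_l^2\le5\cdot2^{-l}d_l$. By \eqref{E:line}, the arc above $I_l$ lies in $E_l$, and its length is at least $d_l$.

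Let $\Omega_L$ be the set of these centres with $L\le y\le2L$. It lies in $B(0,4L)$, and it is measurable, being a Borel image of a rectangle. For fixed $y$, the function $\theta\mapsto\theta(y+b(\theta))$ is right-continuous and of bounded variation. It vanishes at $0$, and its limit at $1$ is at least $y$. The variation of $b$ is at most $\sum_ip_i$, so the jumps of this function have total size at most $\frac12$. It attains every value in $(0,y)$ outside the closed intervals spanned by its jumps. Hence the section of $\Omega_L$ at height $y$ has length at least $y-\frac12\ge\frac34y$, and $|\Omega_L|\ge\frac98L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By dilation we may assume that $t=1$.

We first prove \eqref{E:upper} for a continuous $f\ge0$ with compact support. Put $\lambda_m=f^*(s_m)$ and $f_m=\min\{f,\lambda_{m+1}\}-\min\{f,\lambda_m\}$. Then
\[
f=\min\{f,\lambda_0\}+\sum_{m\ge0}f_m
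\]
everywhere. Each $f_m$ is continuous, is at most $f$, and vanishes outside a set of measure $s_m$. Therefore
\[
\|f_m\|_2\le N_f(s_m),\qquad\|f_m\|_\infty\le s_{m+1}^{-1/2}N_f(s_m),\qquad\|f_m\|_4\le s_{m+1}^{-1/4}N_f(s_m).
\]
Let $|F|=1$. Apply Theorem~\ref{T:N} to $f_m$, with $N\approx2^m$ so large that $2^{-\eta N}\le s_{m+1}^{1/4}$. By \eqref{E:disc},
\[
\int_F\Mc f\dd x\lesssim\lambda_0+\sum_{m\ge0}2^{m/2}N_f(s_m)\lesssim Sf(1).
\]
Taking the supremum over $F$ gives \eqref{E:upper}.

By monotone convergence, the inequality extends to nonnegative lower semicontinuous functions. For a general Borel function $f$, write $|f|=\sum_ic_i\chi_{D_i}$ with $c_i>0$ and Borel sets $D_i$ of finite measure. Enlarging the $D_i$ to open sets, we find lower semicontinuous functions $|f|+u$ with $u\ge0$ and $\|u\|_4$ arbitrarily small. Since $Su(1)\lesssim\|u\|_4$, \eqref{E:upper} follows.

We now prove \eqref{E:lower}. For each $m\ge0$ and each $n\in H_m$ with $a_n>0$, let $\mu_n=\lceil2^ma_n^2/B_m^2\rceil$. Form a list that contains, for each such $n$, exactly $\mu_n$ copies of the pair
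\[
(d,v)=\bigl((e^{-n}/\mu_n)^{1/2},\,f^*(e^{-n})\bigr).
\]
By \eqref{E:disc}, the sum of the products $d\cdot v$ over the list is
\[
\sum_n\mu_n^{1/2}a_n\ge\sum_m2^{m/2}B_m\gtrsim Sf(1).
\]
Order the list so that $d$ is nonincreasing, adding zeros if it is finite. Since $\sum_{n\in H_m}\mu_n\le2^{m+1}$, we have $\sum_{n\le N}\mu_n\le4N$. Hence the $l$-th entry satisfies $d\lesssim e^{-l/8}$.

Keep only the entries in one residue class of $l$ modulo $12$, chosen to carry at least a twelfth of the sum. Renumber them, and multiply each $d$ by a small absolute constant $c_0\le\frac15$. As $e^{3/2}>4$, we obtain a sequence $(d_l,v_l)$ with $d_l$ nonincreasing and
\[
d_l\le4^{-l},\qquad V=\sum_ld_lv_l\gtrsim Sf(1).
\]

Take the sets $E_l$ from Lemma~\ref{L:bes} and put $h=\sum_lv_l\chi_{E_l}$. The sets that stem from a given $n$ have total measure at most $10c_0^2e^{-n}\le\frac12e^{-n}$. Given $\lambda>0$ with $\{h>\lambda\}$ nonempty, let $n_0$ be the least $n$ with $f^*(e^{-n})>\lambda$. Then
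\[
|\{h>\lambda\}|\le\tfrac12\sum_{n\ge n_0}e^{-n}\le e^{-n_0}\le|\{|f|>\lambda\}|.
\]
Thus $h^*\le f^*$. On the other hand, for every $L\ge2$,
\begin{equation}\label{E:big}
\text{each }x\in\Omega_L\text{ admits a radius }r\le4L\text{ with }A_rh(x)\ge\frac V{8\pi L}.
\end{equation}
Consequently $(\Mc h)^*(L^2)\ge V/(8\pi L)$. This is \eqref{E:lower} on $[4,\infty)$, and on $[1,4)$ it follows by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:diff}]
Let $Sf(1)<\infty$. The assertion is local, so we may assume that $f$ has compact support. By dominated convergence, $S(f\chi_{\{|f|>k\}})(1)\to0$ as $k\to\infty$. Bounded functions with compact support can be approximated in $L^4$ by continuous ones. Hence there are continuous $f_k$ with $S(f-f_k)(1)\to0$. By \eqref{E:upper}, $(\Mc(f-f_k))^{**}(1)\to0$. For every $k$,
\[
\limsup_{t\to0}|A_tf-f|\le\Mc(f-f_k)+|f-f_k|,
\]
and the right-hand side tends to zero in $L^1_{\mathrm{loc}}$. So the left-hand side vanishes almost everywhere.

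Now let $Sf(1)=\infty$. For each $k\ge1$ there is an integer $J_k$ with the following property: if $\Omega\subset B(0,8)$ and $|\Omega|\ge4$, then some $J_k$ translates of $k^{-1}\Omega$ cover $B(0,k)$ up to a set of measure $2^{-k}$. Indeed, a translate by a uniformly random vector of $B(0,k+8)$ contains any given point of $B(0,k)$ with probability at least $ck^{-4}$, and we may take independent translates.

The functional $S(\cdot)(1)$ is infinite also on every dilate of $f$. So \eqref{E:big} with $L=2$ provides a function $h_k\ge0$ and a set $\Omega$ as above such that
\[
|\{h_k>\lambda\}|\le2^{-k}J_k^{-1}|\{|f|>\lambda\}|,\qquad\lambda>0,
\]
and such that every $x\in\Omega$ satisfies $A_rh_k(x)=\infty$ for some $r\le8$. Let $z_{k,1},\dots,z_{k,J_k}$ be the corresponding translation vectors, and put
\[
h(x)=\sup_{k,i}h_k\bigl(k(x-z_{k,i})\bigr).
\]
Adding up the distribution functions gives $h^*\le f^*$. By the Borel--Cantelli lemma, for almost every $x$ and all large $k$ there is $r\le8/k$ with $A_rh(x)=\infty$.
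\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:largest}]
Since $t^{1/2}Sf(t)$ is nondecreasing, \eqref{E:upper} gives $\Mc\colon X_0\to Y_0$. Thus (c) implies (a), and it implies (b) by Theorem~\ref{T:diff}. If (c) fails, then $Sf(1)=\infty$ for some $f\in X$. The function $h$ of Theorem~\ref{T:diff} then belongs to $X$, so (a) and (b) both fail. In particular, $X_0$ is optimal.

Suppose that $\Mc\colon X_0\to Z$. For $0<s<1$ let $f^*=(s\ell(s))^{-1/2}\chi_{(0,s)}$ and $t=\sqrt s$. By \eqref{E:Schi}, $\|f\|_{X_0}\approx t^{1/2}Sf(t)\approx1$. By \eqref{E:lower}, a function with rearrangement $r\mapsto\max\{r,t\}^{-1/2}$ has norm in $Z$ bounded independently of $t$. By the Fatou property, $Z$ contains the functions with rearrangement $r^{-1/2}$. It also contains $\Mc1=1$. Every $g\in Y_0$ satisfies $g^*(r)\le\|g\|_{Y_0}\max\{r^{-1/2},1\}$, and so $Y_0\hookrightarrow Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:domain}]
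The functional $\varrho$ is a supremum of r.i.\ norms. It is therefore an r.i.\ norm exactly when it is finite on characteristic functions of sets of finite measure. By \eqref{E:Schi}, this is equivalent to \eqref{E:phi}. By \eqref{E:upper}, $\|\Mc f\|_Y\lesssim\varrho(f)$.

Conversely, let $\Mc\colon Z\to Y$ have norm $C_Z$. Given $f\in Z$ and $t>0$, take $h$ from Theorem~\ref{T:main}. Then
\[
\varphi(t)Sf(t)\lesssim\|\Mc h\|_Y\le C_Z\|h\|_Z\le C_Z\|f\|_Z .
\]
Hence $\varrho(f)\lesssim C_Z\|f\|_Z$. This proves both the optimality and the necessity of \eqref{E:phi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:LZ}]
Write $X=X^{q,\alpha}$. For a sequence $\gamma=(\gamma_m)_{m\ge0}$ put $[\gamma]=\|2^{m(\alpha-\kappa)}\gamma_m\|_{\ell^q}$. We have $\|n^\alpha a_n\|_{\ell^q}\lesssim\|f\|_X$, and $B_m\le2^{m(\kappa-1/2)}\|a\|_{\ell^q(H_m)}$ by H\"older's inequality. Hence
\begin{equation}\label{E:LZ1}
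[(2^{m/2}B_m)_m]\lesssim\|f\|_X .
\end{equation}

To reverse this, let $H_m'=\{2^m\}$ if $q\le2$, and $H_m'=H_m$ if $q>2$. Let $e_m$ be the radially nonincreasing function with
\[
e_m^*=(2^m\,\#H_m')^{-1/2}\sum_{n\in H_m'}e^{n/2}\chi_{(0,e^{1-n})}.
\]
Whenever $f^*=\sum_nc_ne^{n/2}\chi_{(0,e^{1-n})}$ with $c_n\ge0$, we have $e^{-k/2}f^{**}(e^{-k})\lesssim\sum_nc_ne^{-|n-k|/2}$, and therefore $\|f\|_X\lesssim\|n^\alpha c_n\|_{\ell^q}$. It follows that, for $\gamma_m\ge0$,
\begin{equation}\label{E:LZ2}
\Bigl\|\sum_m\gamma_me_m\Bigr\|_X\lesssim[\gamma],
\end{equation}
while the function $\sum_m\gamma_me_m$ satisfies $2^{m/2}B_m\ge\gamma_m$. By \eqref{E:disc}, \eqref{E:LZ1} and \eqref{E:LZ2}, the embedding $X\hookrightarrow X_0$ holds if and only if $\sum_m\gamma_m\lesssim[\gamma]$ for all nonnegative $\gamma$. This happens exactly when $\alpha>\kappa$, or $q=1$ and $\alpha=\kappa=\frac12$. Theorem~\ref{T:largest} now gives the first assertion.

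Let $\alpha>\kappa$. The functional $\|\cdot\|_Y$ is an r.i.\ norm. Splitting $(0,1)$ at the points $s_m$ shows that
\[
\|g\|_Y\approx[\gamma(g)],\qquad\text{where }\gamma_m(g)=\sup_{0<s\le s_m}s^{1/2}g^{**}(s).
\]
By \eqref{E:upper} and \eqref{E:disc}, $\gamma_m(\Mc f)\lesssim\sum_{k\ge m}2^{k/2}B_k$. The weights $2^{m(\alpha-\kappa)}$ grow geometrically, so \eqref{E:LZ1} yields $\Mc\colon X\to Y$.

Finally, suppose that $\Mc\colon X\to Z$. Let $g\in Y$ and $\gamma=\gamma(g)$. Since $N_{e_{m+2}}(s_{m+2})\gtrsim2^{-m/2}$, formula \eqref{E:S} gives $s_{m+1}^{1/2}Se_{m+2}(s_{m+1})\gtrsim1$. By Theorem~\ref{T:main}, there are $h_m\ge0$ with $h_m^*\le e_{m+2}^*$ and $(\Mc h_m)^*(r)\gtrsim r^{-1/2}$ for $r\ge s_{m+1}$. Put
\[
h=\gamma_0+\sum_{m\ge0}\gamma_mh_m .
\]
Then $h^{**}\le\gamma_0+(\sum_m\gamma_me_{m+2})^{**}$, so $\|h\|_X\lesssim\|g\|_Y$ by \eqref{E:LZ2}. For $s_{m+1}\le r\le s_m$ we have $(\Mc h)^*(r)\gtrsim\gamma_mr^{-1/2}\ge g^*(r)$, and for $r\ge1$ we have $(\Mc h)^*(r)\ge\gamma_0\ge g^*(r)$. Hence $\|g\|_Z\lesssim\|\Mc h\|_Z<\infty$, and $Y\hookrightarrow Z$.
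\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} C. Bennett and R. Sharpley, \emph{Interpolation of Operators}, Academic Press, 1988.

\bibitem{B1} J. Bourgain, Estimations de certaines fonctions maximales, \emph{C. R. Acad. Sci. Paris S\'er. I} 301 (1985).

\bibitem{B2} J. Bourgain, Averages in the plane over convex curves and maximal operators, \emph{J. Analyse Math.} 47 (1986).

\bibitem{EMMP} D. E. Edmunds, Z. Mihula, V. Musil and L. Pick, Boundedness of classical operators on rearrangement-invariant spaces, \emph{J. Funct. Anal.} 278 (2020), 108341.

\bibitem{F} A. Fiorenza, Duality and reflexivity in grand Lebesgue spaces, \emph{Collect. Math.} 51 (2000).

\bibitem{FK} A. Fiorenza and G. E. Karadzhov, Grand and small Lebesgue spaces and their analogs, \emph{Z. Anal. Anwendungen} 23 (2004).

\bibitem{GH} H. Y. Gunduz and J. Hickman, Bourgain's proof of the circular maximal theorem: an exposition, arXiv:2609.04471.

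\bibitem{K} U. Keich, On $L^p$ bounds for Kakeya maximal functions and the Minkowski dimension in $\R^2$, \emph{Bull. London Math. Soc.} 31 (1999).

\bibitem{Lec} M. A. Leckband, A note on the spherical maximal operator for radial functions, \emph{Proc. Amer. Math. Soc.} 100 (1987).

\bibitem{Lee} S. Lee, Endpoint estimates for the circular maximal function, \emph{Proc. Amer. Math. Soc.} 131 (2003).

\bibitem{MSS} G. Mockenhaupt, A. Seeger and C. D. Sogge, Wave front sets, local smoothing and Bourgain's circular maximal theorem, \emph{Ann. of Math.} 136 (1992).

\bibitem{R} J. Ramos, A refinement of the Strichartz inequality for the wave equation with applications, \emph{Adv. Math.} 230 (2012).

\bibitem{Sch} W. Schlag, A geometric proof of the circular maximal theorem, \emph{Duke Math. J.} 93 (1998).

\bibitem{STW} A. Seeger, T. Tao and J. Wright, Endpoint mapping properties of spherical maximal operators, \emph{J. Inst. Math. Jussieu} 2 (2003).

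\bibitem{St} E. M. Stein, Maximal functions. I. Spherical means, \emph{Proc. Nat. Acad. Sci. U.S.A.} 73 (1976).

\bibitem{T} T. Tao, Endpoint bilinear restriction theorems for the cone, and some sharp null form estimates, \emph{Math. Z.} 238 (2001).

\bibitem{TVV} T. Tao, A. Vargas and L. Vega, A bilinear approach to the restriction and Kakeya conjectures, \emph{J. Amer. Math. Soc.} 11 (1998).

\bibitem{W} T. Wolff, A sharp bilinear cone restriction estimate, \emph{Ann. of Math.} 153 (2001).

\end{thebibliography}

\end{document}
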